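\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}

\begin{document}

\begin{center}
{\LARGE\bf Weyl's law for diffusion operators with\\[4pt] measurable coefficients changing sign}
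\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.}
We study the spectral problem $-\div(\sigma\nabla u)=\lambda m u$ in a bounded open subset of $\R^d$. The real coefficients $\sigma$ and $m$ are merely bounded and measurable, and both may change sign. The problem is then not self-adjoint, and its eigenvalues can be complex. For $d\ge3$, we prove that Weyl's law holds as soon as the source term problem is well-posed for one value of $\lambda$. Neither regularity nor ellipticity with a parameter is needed. For $d=2$, we obtain the same result unless all four combinations of signs of $\sigma$ and $m$ are present. We also bound from below the number of real eigenvalues. The method gives Weyl's law for lossy inclusions of arbitrary shape, for Maxwell's equations with sign-changing permittivity and permeability, and for interior transmission eigenvalues with an $L^\infty$ index on an arbitrary bounded open set. Two examples show that the law fails in dimension one and at the critical contrast $-1$.

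\section{Introduction}

Let $\Om$ be a bounded open subset of $\R^d$, $d\ge2$, and set $V=H^1_0(\Om)$. When $\Om$ is Lipschitz (not necessarily connected), we allow $V$ to be any closed subspace of $H^1(\Om)$ containing $H^1_0(\Om)$. Let $\sigma$ be a bounded measurable function on $\Om$ with values in the real symmetric $d\times d$ matrices, and let $m\in L^\infty(\Om)$ be real. No sign is imposed on either function. We consider the problem
\begin{equation}\label{Pb}
\begin{array}{|l}
\mbox{Find }(\lambda,u)\in\C\times(V\setminus\{0\})\mbox{ such that}\\[4pt]
\displaystyle\int_\Om\sigma\nabla u\cdot\nabla\overline v\,dx=\lambda\int_\Om m\,u\overline v\,dx,\qquad\forall v\in V.
\end{array}
\end{equation}
Let $V^*$ be the antidual of $V$ and $\iota:V\to L^2(\Om)$ the embedding. The two forms in (\ref{Pb}) define the operators $A=\nabla^*\sigma\nabla$ and $M=\iota^*m\iota$ from $V$ to $V^*$. We work under the following hypothesis.

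\begin{assumption}\label{A1}
The operator $A-\lambda M:V\to V^*$ is an isomorphism for at least one $\lambda\in\C$.
\end{assumption}

\noindent Since $M$ is compact, the spectrum is then a discrete set of eigenvalues of finite algebraic multiplicity. We always repeat them according to this multiplicity. If $m>0$, Assumption \ref{A1} just says that $A$ is Fredholm. For two homogeneous materials, this is true when the interface is smooth and the contrast differs from $-1$, or when it is Lipschitz and the contrast lies outside a critical interval \cite{BCC12}.

How many eigenvalues of modulus at most $t$ does Problem (\ref{Pb}) have, and where do they lie? We say that a family $(\lambda_j)$ \emph{obeys Weyl's law with constants $(c_+,c_-)$} if, for all $\theta\in(0;\pi/2)$,
\[
\#\{j:\ |\lambda_j|\le t,\ |\arg(\pm\lambda_j)|<\theta\}=c_\pm t^{d/2}+o(t^{d/2}),\qquad t\to+\infty,
\]
while only $o(t^{d/2})$ of the $\lambda_j$ of modulus at most $t$ lie outside these two sectors. We shall see that Assumption \ref{A1} forces the matrix $\sigma(x)$ to be definite almost everywhere. For $\alpha,\beta\in\{+,-\}$, set
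\begin{equation}\label{cab}
c_{\alpha\beta}:=\gamma_d\int_{\{\alpha\sigma>0,\ \beta m>0\}}\frac{|m|^{d/2}}{|\det\sigma|^{1/2}}\,dx,\qquad \gamma_d:=\frac{|B(0,1)|}{(2\pi)^d}.
\end{equation}
Our main result is that the eigenvalues of (\ref{Pb}) obey Weyl's law with
\begin{equation}\label{cpm}
c_+=c_{++}+c_{--},\qquad c_-=c_{+-}+c_{-+}.
\end{equation}
We prove this without further hypothesis for $d\ge3$. For $d=2$, we prove it when one of the four numbers $c_{\alpha\beta}$ vanishes. This covers a dielectric in contact with a metal, with a double negative metamaterial, or with both. The remaining planar case is left open.

\medskip
For uniformly positive $\sigma$, the law is due to Birman and Solomyak \cite{BS72}. For sign-changing $\sigma$ and $m=1$, Chesnel, Claeys and Nazarov \cite{CCN} described each individual eigenvalue when the negative material fills a small smooth inclusion. They point out that their analysis does not extend to a sign-changing $m$, because complex spectrum can appear. Mandel, Moitier and Verf\"urth \cite{MMV} proved a lower bound $1+|\lambda_j|\ge c(1+|j|)^{2/d}$ for positive $m$. They list as open problems the reverse bound, Weyl's law, and the case of a sign-changing $m$.

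Problem (\ref{Pb}) also contains the interior transmission eigenvalue problem of inverse scattering. There, Weyl's law has been established for smooth coefficients and boundaries by Lakshtanov and Vainberg \cite{LV12}, Robbiano \cite{Rob} and Petkov and Vodev \cite{PV}, the last work including a remainder estimate. The weakest hypotheses known to us are those of Nguyen and Nguyen \cite{NN} (continuous coefficients, $C^2$ boundary, complementing conditions) and of Fornerod and Nguyen \cite{FN} (differentiable coefficients, $C^3$ boundary). We remove these regularity requirements.

The difficulty is that the min--max principle is lost. Its usual substitute, which goes back to Agmon \cite{Agm}, is a resolvent estimate along rays. Such an estimate comes from ellipticity with a parameter at the interface. It is not available for rough coefficients, and even for a flat interface this ellipticity fails when $\sigma m$ takes the same value on both sides. We use no such estimate. Instead, we show that a single bounded inverse is enough to make the solution operator normal up to a negligible error. We then bound a perturbation determinant from above, and deduce the matching lower bound from Hopf's lemma. The calculus of negligible operators is that of Birman and Solomyak. The use of perturbation determinants to compare spectra goes back to Keldysh, Matsaev and Markus \cite{GK1,MM}. Counting real eigenvalues with signs is an idea of Lakshtanov and Vainberg \cite{LV13}.

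\medskip
The paper is organized as follows. Section \ref{Smodel} introduces the model operators, and Section \ref{Ssource} uses them to approximate the solution operator of the source term problem. We count the real eigenvalues in Section \ref{Sreal} and all the eigenvalues in Section \ref{Scomplex}. Sections \ref{Strans} and \ref{Smax} deal with transmission eigenvalues and with Maxwell's equations. Section \ref{Sex} contains two counterexamples, and the classical facts we use are gathered in an appendix. The main result is Theorem \ref{Tmain}. It is complemented by Theorem \ref{Treal} (real eigenvalues), Theorem \ref{Tloss} (lossy inclusions), Theorem \ref{Ttrans} (transmission eigenvalues) and Theorem \ref{Tmax} (Maxwell's equations).

\section{Model operators}\label{Smodel}

\subsection{Negligible operators}

For a compact operator $X$, let $N(y;X)$ be the number of its singular values $s_j(X)$ larger than $y>0$. If $X$ is self-adjoint, let $N_\pm(y;X)$ be the number of eigenvalues of $\pm X$ larger than $y$. For $\rho>0$, set
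\[
[X]_\rho:=\limsup_{y\to0}\,y^\rho N(y;X).
\]
We call $X$ \emph{$\rho$-negligible} if $[X]_\rho=0$. For operators depending on a parameter $\eta>0$, we write $X_\eta\approx_\rho Y_\eta$ if $[X_\eta-Y_\eta]_\rho\to0$ as $\eta\to0$. The rules for handling $[\,\cdot\,]_\rho$ are recalled in Lemma \ref{LA1} and will be used freely. From now on, $\rho:=d/2$.

We regard $\Om$ as a subset of a large flat torus $\T$, and also denote by $\iota$ the embedding of $H^1(\T)$ in $L^2(\T)$.

\begin{lemma}\label{Lsmall}
We have $[\iota]_d<\infty$. If the functions $\phi_\eta$ are uniformly bounded and tend to $0$ in measure, then $\phi_\eta\iota\approx_d0$. Both statements hold on $H^1(\T)$ and on $V$.
\end{lemma}

\begin{proof}
There is a bounded extension operator from $V$ to $H^1(\T)$, so it suffices to work on $\T$. There we may replace $\iota$ by $\Lambda^{-1}$, where $\Lambda=(1-\Delta)^{1/2}$, and the first claim is clear.

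Let $|\phi|\le1$ and $\eps\in(0;1)$. Split $\phi\Lambda^{-1}$ according to the spectral regions $\Lambda\le\eps t$, $\eps t<\Lambda\le2t$ and $\Lambda>2t$. The first piece has rank at most $C(\eps t)^d$. The third has norm at most $1/(2t)$. The square of the Hilbert--Schmidt norm of the second is at most $C\|\phi\|_{L^2}^2t^d(\eps t)^{-2}$, so it has at most $C\|\phi\|^2_{L^2}\eps^{-2}t^d$ singular values above $1/(2t)$. Hence $[\phi\iota]_d\le C(\eps^d+\eps^{-2}\|\phi\|_{L^2}^2)$, which gives the second claim.
\end{proof}

\subsection{Frozen coefficients}\label{Sfrozen}

Let $\Phi$ be a finite list of bounded measurable functions on $\Om$, and let $\eta>0$. By Lusin's theorem, $\Phi$ is continuous on a compact set $E\subset\Om$ with $|\Om\setminus E|<\eta$. We choose $E$ so that our almost everywhere hypotheses on $\Phi$ hold at all its points. Take a grid so fine that the cubes $Q$ meeting $E$ lie in $\Om$ and that $\Phi$ oscillates by less than $\eta$ on each $Q\cap E$. Only these cubes are retained. Let $\Phi_Q$ be a value of $\Phi$ on $Q\cap E$, and set $\Phi^\eta:=\sum_Q\Phi_Q1_Q$. Finally, choose smooth functions $0\le\chi_Q\le1$, supported in the interior of $Q$, such that $\sum_Q|\{x\in Q:\chi_Q\ne1\}|<\eta$. As $\eta\to0$,
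\begin{equation}\label{inmeasure}
\Phi^\eta\to\Phi\quad\mbox{ and }\quad\sum_Q\chi_Q^2\to1\qquad\mbox{boundedly and in measure on }\Om.
\end{equation}
Our model operators have the form $\sum_Q\chi_QT_Q\chi_Q$, where the $T_Q$ are Fourier multipliers on $\T$, with smooth symbols of order $-2$ or $0$ bounded uniformly in $Q$ and $\eta$. They have the following property.
\begin{itemize}
\item[(E)] The essential norm of $\sum_Q\chi_QT_Q\chi_Q$ is bounded independently of $\eta$, from $L^2$ to $H^2$ if the order is $-2$, and from $H^1$ to $H^1$ if the order is $0$.
\end{itemize}
Indeed, the terms in which a derivative falls on a cut-off function are compact, and the other terms act in disjoint cubes.

For a constant positive definite matrix $a$, set $g_a:=(1-\div a\nabla)^{-1}$ on $\T$. The classical Weyl law for pseudodifferential operators of negative order \cite{BS77} gives, for smooth $\chi\ge0$,
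\begin{equation}\label{Weylmodel}
\lim_{y\to0}y^\rho N(y;\chi g_a\chi)=\gamma_d(\det a)^{-1/2}\int\chi^d\,dx.
\end{equation}

\section{Analysis of the source term problem}\label{Ssource}

\subsection{Approximation of the solution operator}

We first check that the constants (\ref{cab}) make sense.

\begin{lemma}\label{Ldef}
Under Assumption \ref{A1}, we have $\sigma=sa$, where $s$ takes the values $\pm1$ and $a$ is uniformly positive definite.
\end{lemma}

\begin{proof}
Fix a unit vector $\xi$ and $\psi\in C_0^\infty(\Om)$, and set $u_k=k^{-1}e^{ik\xi\cdot x}\psi$. As $k\to\infty$, we have $\|u_k\|_V\to\|\psi\|_{L^2}$ and $Mu_k\to0$. Write $\psi\sigma\xi=\psi(\sigma\xi\cdot\xi)\xi+b$ with $b\cdot\xi=0$. Then $\nabla^*(e^{ik\xi\cdot x}b)\to0$ in $V^*$. Indeed, for smooth compactly supported $b\perp\xi$ this functional equals $-\iota^*(e^{ik\xi\cdot x}\div b)$, with $\iota^*$ compact, and the general case follows by density. Assumption \ref{A1} therefore gives $\|\psi\|_{L^2}\le C\|(\sigma\xi\cdot\xi)\psi\|_{L^2}$, with $C$ independent of $\psi$ and $\xi$. So, for almost every $x$, we have $|\sigma(x)\xi\cdot\xi|\ge1/C$ on the whole unit sphere. The sphere is connected, and the lemma follows.
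\end{proof}

\noindent In the next proposition we allow a complex $s$, in view of Theorem \ref{Tloss}.

\begin{proposition}\label{Papprox}
Let $\sigma=sa$, where $s$ is measurable, $|s|=1$, and $a$ is real symmetric, bounded and uniformly positive definite. Let $B:V^*\to V$ be bounded, with $BA-I$ compact, and set $G:=\iota B\iota^*$. If $\phi,\psi\in L^\infty(\Om)$ and $q:=\phi\psi/s$ is real, then $\Im(\phi G\psi)$ is $\rho$-negligible and
\[
\lim_{y\to0}y^\rho N_\pm\big(y;\Re(\phi G\psi)\big)=\gamma_d\int_\Om q_\pm^\rho\,(\det a)^{-1/2}\,dx,\qquad q_\pm:=\max(\pm q,0).
\]
In particular, $\phi G\psi$ is $\rho$-negligible if $\phi\psi=0$.
\end{proposition}

\begin{proof}
Freeze $\Phi=(s,a,\phi,\psi)$ as in \S\ref{Sfrozen} and set
\[
P_\eta:=\sum_Q s_Q^{-1}\chi_Qg_{a_Q}\chi_Q .
\]
This operator maps $L^2(\Om)$ to $H^2$ functions with compact support in $\Om$, hence to $V$. By (E), $[P_\eta:L^2\to V]_d$ is bounded independently of $\eta$, and the same is true for the $L^2$-adjoint of $P_\eta$.

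The operator $-\div(a_Q\nabla\chi_Qg_{a_Q}\chi_Q\,\cdot)$ is the sum of $\chi_Q^2$ and a compact operator on $L^2$. Integrating by parts in each cube, we find
\[
AP_\eta=\nabla^*(\sigma-\sigma^\eta)\nabla P_\eta+\iota^*\Big(\sum_Q\chi_Q^2+C_\eta\Big),
\]
with $C_\eta$ compact. The operator $\nabla P_\eta$ maps $L^2$ to $H^1(\T)^d$ with bounded essential norm. So Lemma \ref{Lsmall} and (\ref{inmeasure}) show that the first term is $\approx_d0$. They also show that the second is $\approx_d\iota^*$. Thus $AP_\eta\approx_d\iota^*$. Now
\begin{equation}\label{param}
G-\iota P_\eta=\iota B(\iota^*-AP_\eta)+\iota(BA-I)P_\eta .
\end{equation}
Since $[\iota]_d<\infty$ and $BA-I$ is compact, we deduce that $G\approx_\rho\iota P_\eta$.

By Lemma \ref{Lsmall} again, $(\phi-\phi^\eta)\iota P_\eta\approx_\rho0$. Taking adjoints, we get likewise $\iota P_\eta(\psi-\psi^\eta)\approx_\rho0$. Therefore
\[
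\phi G\psi\approx_\rho\sum_Qq_Q\,\chi_Qg_{a_Q}\chi_Q .
\]
The right-hand side is an orthogonal sum of self-adjoint operators, whose eigenvalue asymptotics is given by (\ref{Weylmodel}). We conclude with (\ref{inmeasure}) and Lemma \ref{LA1}(d).
\end{proof}

\subsection{Reduction to a compact operator}\label{Sred}

All the lossless problems in this paper have the form $(L-\lambda\Gamma^*J\Gamma)U=0$. Here $L$ is a bounded Hermitian operator from a Hilbert space to its antidual, $\Gamma$ is a compact operator with values in a Hilbert space $\cH=\cH_+\oplus\cH_-$, and $J=I\oplus(-I)$. If the pencil is invertible for one $\lambda$, its spectrum is discrete, so it is invertible for some real $\lambda_0$. Set
\begin{equation}\label{red}
B:=(L-\lambda_0\Gamma^*J\Gamma)^{-1},\qquad\cG:=\Gamma B\Gamma^* .
\end{equation}
Then $\cG$ is compact and self-adjoint. The nonzero eigenvalues of $B\Gamma^*J\Gamma$ and of $J\cG$ coincide, with their multiplicities. So the eigenvalues of the pencil are the numbers $\lambda_0+\lambda_j(J\cG)$, where $\lambda_j(X)$ denotes the \emph{characteristic values} of $X$, that is, the inverses of its nonzero eigenvalues. The shift by $\lambda_0$ has no effect on the asymptotic statements below.

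Write $\cG=\cG_{\rm d}+\cG_{\rm o}$, where $\cG_{\rm d}=\cG_+\oplus\cG_-$ is the diagonal part of $\cG$ in $\cH_+\oplus\cH_-$.

\begin{definition}
The pair $(\cG,J)$ is \emph{asymptotically diagonal with constants $c_{\alpha\beta}$} if $\cG_{\rm o}$ is $\rho$-negligible and $\lim_{y\to0}y^\rho N_\alpha(y;\cG_\beta)=c_{\alpha\beta}$ for all $\alpha,\beta\in\{+,-\}$.
\end{definition}

\noindent For Problem (\ref{Pb}), we take $L=A$, $\cH_\pm=L^2(\{\pm m>0\})$ and $\Gamma=|m|^{1/2}\iota$. The blocks of $\cG$ are then the operators $m_\alpha^{1/2}Gm_\beta^{1/2}$. Lemma \ref{Ldef} and Proposition \ref{Papprox} give the following result.

\begin{corollary}\label{Cdiag}
Under Assumption \ref{A1}, the pair associated with Problem (\ref{Pb}) is asymptotically diagonal with the constants (\ref{cab}).
\end{corollary}

\section{Study of the real spectrum}\label{Sreal}

\begin{proposition}\label{Preal}
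Let $(\cG,J)$ be asymptotically diagonal with constants $c_{\alpha\beta}$, and let $0\le r_1<r_2$. Then
\[
\liminf_{t\to+\infty}\,t^{-\rho}\sum_{r_1t\le\tau\le r_2t}\dim\ker(I-\tau J\cG)\ \ge\ |c_{++}-c_{--}|\,(r_2^\rho-r_1^\rho).
\]
The same bound holds for $-r_2t\le\tau\le-r_1t$, with $|c_{+-}-c_{-+}|$ in place of $|c_{++}-c_{--}|$.
\end{proposition}

\begin{proof}
Let $\Xi(Y)$ be the spectral flow from $J$ to $Y$ (see Lemma \ref{LA3}), and fix $\eps\in(0;1)$. The operator $t\cG_{\rm o}$ is the sum of a self-adjoint operator of norm at most $\eps$ and one of rank $N(\eps/t;\cG_{\rm o})=o(t^\rho)$. Hence
\[
\Xi(J-\eps-t\cG_{\rm d})-o(t^\rho)\ \le\ \Xi(J-t\cG)\ \le\ \Xi(J+\eps-t\cG_{\rm d})+o(t^\rho).
\]
The operators in the outer terms are diagonal. On $\cH_+$, the eigenvalues that have crossed zero downwards come from the large positive eigenvalues of $\cG_+$. On $\cH_-$, those that have crossed upwards come from the large negative eigenvalues of $\cG_-$. This gives
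\[
\Xi(J\pm\eps-t\cG_{\rm d})=\big(c_{--}(1\mp\eps)^{-\rho}-c_{++}(1\pm\eps)^{-\rho}\big)t^\rho+o(t^\rho).
\]
Letting $\eps\to0$, we obtain $\Xi(J-t\cG)=(c_{--}-c_{++})t^\rho+o(t^\rho)$. The sum to be estimated is at least $|\Xi(J-r_2t\cG)-\Xi(J-r_1t\cG)|$, which proves the first claim. The second follows on replacing $\cG$ by $-\cG$.
\end{proof}

\noindent Together with Corollary \ref{Cdiag}, this yields our result on the real spectrum.

\begin{theorem}\label{Treal}
Let $d\ge2$ and let Assumption \ref{A1} hold. Then Problem (\ref{Pb}) has at least $|c_{++}-c_{--}|\,t^{d/2}-o(t^{d/2})$ eigenvalues in $[0;t]$, and at least $|c_{+-}-c_{-+}|\,t^{d/2}-o(t^{d/2})$ in $[-t;0]$. This remains true if one counts geometric multiplicities.
\end{theorem}

\section{Study of the complex spectrum}\label{Scomplex}

For a compact operator $X$ with $[X]_\rho<\infty$, introduce the measures
\[
\nu^X_t:=t^{-\rho}\sum_j\delta_{\lambda_j(X)/t},\qquad t>0.
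\]
By Weyl's inequality (Lemma \ref{LA2}),
\begin{equation}\label{mass}
\nu_t^X(\{|z|\le r\})\le Cr^\rho,\qquad\forall r,t>0.
\end{equation}
So every sequence $t_k\to+\infty$ has a subsequence along which $\nu^X_{t_k}$ converges vaguely on $\C$.

Throughout this section, $H$ is a compact normal operator whose characteristic values lie on two distinct rays $\cR_1$, $\cR_2$ issued from $0$. We suppose that $\cR_k$ carries $c_kt^\rho+o(t^\rho)$ characteristic values of modulus at most $t$, with $c_k\ge0$. Then $\nu_t^H$ converges to the measure $\nu^H$ on $\cR_1\cup\cR_2$ such that $\nu^H(\cR_k\cap\{|z|\le r\})=c_kr^\rho$. We want to show that a $\rho$-negligible perturbation $S$ does not change this limit. We first prove it for an average of the operators $H+\omega S$, and then remove the average.

\subsection{Comparison on average}

\begin{lemma}\label{Lavg}
Let $S$ be $\rho$-negligible and let $p>\rho$ be an integer. Suppose that $t_k\to+\infty$ and that $\nu_{t_k}^{H+\omega S}\to\nu^\omega$ for each $p$-th root of unity $\omega$. Set $\overline\nu:=p^{-1}\sum_\omega\nu^\omega$. Assume that there are finitely many rays issued from $0$ whose complement consists of sectors of opening larger than $\pi/\rho$, and that $\overline\nu\ge\nu^H$ in these open sectors. Then $\overline\nu=\nu^H$.
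\end{lemma}

\begin{proof}
\textbf{Step 1: a perturbation determinant.}
Set $e(z):=(1-z)\exp(\sum_{k=1}^{p-1}z^k/k)$. Let $D_X(\lambda):=\prod_je(\lambda/\lambda_j(X))$ be the regularized determinant of order $p$ of $I-\lambda X$ \cite[Chap.~IV]{GK1}. With $T(\lambda):=\lambda(I-\lambda H)^{-1}S$, we claim that
\begin{equation}\label{detid}
F(\lambda):=\det\big(I-T(\lambda)^p\big)=D_H(\lambda)^{-p}\prod_{\omega^p=1}D_{H+\omega S}(\lambda).
\end{equation}
Suppose first that $H$ and $S$ have finite rank. We have $I-\lambda(H+\omega S)=(I-\lambda H)(I-\omega T)$ and $\prod_\omega(I-\omega T)=I-T^p$, so (\ref{detid}) holds with ordinary determinants. The exponential factors cancel, because $\sum_\omega\tr(H+\omega S)^k=p\tr H^k$ for $k<p$. The general case follows by continuity in the Schatten norm of order $p$.

Set $u_t(\lambda):=t^{-\rho}\log|F(t\lambda)|$. For $\lambda$ in a compact subset of $\C\setminus(\cR_1\cup\cR_2)$, the norm of $(I-t\lambda H)^{-1}$ is bounded uniformly in $t>0$, since $H$ is normal. Weyl's inequality then gives
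\begin{equation}\label{upper}
u_t(\lambda)\le t^{-\rho}\sum_j\log\big(1+(Cts_j(S))^p\big)=t^{-\rho}\int_0^\infty N\Big(\frac y{Ct};S\Big)\frac{py^{p-1}}{1+y^p}\,dy .
\end{equation}
As $0<\rho<p$, the right-hand side is bounded for $t>0$. By dominated convergence, it tends to $0$ as $t\to+\infty$.

\medskip\noindent
\textbf{Step 2: compactness.}
Let $\vartheta_t:=\sum_\omega\nu_t^{H+\omega S}-p\nu_t^H$. By (\ref{detid}), $u_t=v_t+\Re\pi_t$, where
\[
v_t(\lambda):=\int_{|z|\le1}\log|1-\lambda/z|\,d\vartheta_t(z)+\int_{|z|>1}\log|e(\lambda/z)|\,d\vartheta_t(z)
\]
and $\pi_t$ is a polynomial of degree less than $p$ with $\pi_t(0)=0$. As functions of $\lambda$ on a fixed disc, the two integrands have $L^2$ norms $O(1+|\log|z||)$ and $O(|z|^{-p})$ respectively. By (\ref{mass}), the family $(v_t)_{t>0}$ is bounded in $L^2_{\rm loc}(\C)$.

The family $(\pi_t)_{t>0}$ is bounded too. Otherwise, we divide by the norm of $\pi_t$ and pass to a subsequence. Using (\ref{upper}), we obtain a nonzero polynomial which vanishes at $0$ and whose real part is nonpositive off the rays, hence on $\C$. This is impossible. Thus $(u_t)_{t>0}$ is bounded in $L^2_{\rm loc}(\C)$.

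Let $U$ be a weak limit point of $(u_{t_k})$. It satisfies
\begin{equation}\label{limitU}
U\le0\ \mbox{ a.e.},\qquad\Delta U=2\pi p\,(\overline\nu-\nu^H),\qquad\|U(r\,\cdot)\|_{L^2(\{|\lambda|<1\})}\le Cr^\rho,\quad\forall r>0.
\end{equation}
These relations come respectively from (\ref{upper}), from $\Delta u_t=2\pi\vartheta_t$, and from the identity $u_t(r\lambda)=r^\rho u_{rt}(\lambda)$.

\medskip\noindent
\textbf{Step 3: Hopf's argument.}
Consider one of the sectors in the statement, and rotate it so that its bisector is the positive axis. In this sector $U$ is subharmonic and nonpositive. If it does not vanish identically, it is negative everywhere. Choose $\beta<\rho$ such that the sector contains the arc $|\lambda|=1$, $|\arg\lambda|\le\pi/(2\beta)$. By upper semicontinuity, $U\le-c<0$ on this arc. The maximum principle then gives
\[
U(\lambda)\le-c\Re\lambda^\beta\qquad\mbox{for }|\lambda|<1,\ |\arg\lambda|<\pi/(2\beta).
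\]
Since $\beta<\rho$, this contradicts the last estimate in (\ref{limitU}) as $r\to0$. Hence $U=0$ almost everywhere in $\C$, and $\overline\nu=\nu^H$.
\end{proof}

\subsection{Removing the average}

\begin{proposition}\label{Prays}
Assume that both angles formed by $\cR_1$ and $\cR_2$ are larger than $\pi/\rho$. If $S$ is $\rho$-negligible, then $\nu_t^{H+S}\to\nu^H$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
The hypothesis implies $\rho>1$. Take $p$, $(t_k)$ and $\nu^\omega$ as in Lemma \ref{Lavg}. It suffices to prove that $\nu^\omega=\nu^H$ for all $\omega$. Since $\nu^H$ vanishes off the two rays, the lemma applies and gives $\overline\nu=\nu^H$. In particular, each $\nu^\omega$ is carried by $\cR_1\cup\cR_2$.

Choose $\theta$ such that $\ell(z):=\Re(e^{i\theta}/z)$ is positive on $\cR_1$ and negative on $\cR_2$. Let $X=H+\omega S$ and $Y=\Re(e^{i\theta}X)$. By Lemma \ref{LA2}, the numbers $\ell(\lambda_j(X))$ are diagonal entries of $Y$ in an orthonormal system. Jensen's inequality gives, for $r>0$,
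\[
\int(\ell-r)_+\,d\nu_t^X\le t^{-\rho}\tr(tY-r)_+=t^{1-\rho}\int_{r/t}^\infty N_+(y;Y)\,dy .
\]
By Lemma \ref{LA1}(d), $y^\rho N_+(y;Y)$ has the same limit as $y^\rho N_+(y;\Re(e^{i\theta}H))$. Since $\rho>1$, the right-hand side therefore tends to $\int(\ell-r)_+\,d\nu^H$, which is finite. Hence
\[
\int(\ell-r)_+\,d\nu^\omega\le\int(\ell-r)_+\,d\nu^H .
\]
The average of these inequalities over $\omega$ is an equality, so each of them is an equality. As $r>0$ is arbitrary, $\nu^\omega=\nu^H$ on $\cR_1$. The same argument applies to $\cR_2$.
\end{proof}

\begin{remark}
For two opposite rays, Proposition \ref{Prays} can also be derived from Matsaev's theorem on Volterra operators \cite{GK2}. The strict inequality on the angles is necessary. The operator $f\mapsto i\int_0^xf$ on $L^2(0;1)$ has no eigenvalue, although it is a rank one perturbation of a self-adjoint operator with eigenvalues $\pm1/((2j-1)\pi)$. This is why the dimension $d=2$ needs a separate argument.
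\end{remark}

\begin{proposition}\label{Pkrein}
Let $(\cG,J)$ be asymptotically diagonal with constants $c_{\alpha\beta}$. If $d=2$, assume that one of these constants vanishes. Then the characteristic values of $J\cG$ obey Weyl's law with the constants (\ref{cpm}).
\end{proposition}

\begin{proof}
Write $J\cG=H+S$, with $H=\cG_+\oplus(-\cG_-)$ and $S=J\cG_{\rm o}$. The operator $H$ is self-adjoint, its constants on the half-axes $\R_\pm$ are the $c_\pm$ of (\ref{cpm}), and $S$ is $\rho$-negligible. It suffices to prove that $\nu_t^{H+S}\to\nu^H$. For $d\ge3$ we have $\pi>\pi/\rho$, and this is Proposition \ref{Prays}.

Let $d=2$, so that $\rho=1$, and let $\nu$ be a limit point of $\nu_t^{H+S}$. We use Lemma \ref{Lavg} with $p=2$. The operator $H-S=J(H+S)J$ is similar to $H+S$, so $\overline\nu=\nu$. Since one of the four constants vanishes, we have $|c_{++}-c_{--}|=c_+$ or $|c_{+-}-c_{-+}|=c_-$. By Proposition \ref{Preal}, $\nu\ge\nu^H$ on the corresponding half-axis. Thus $\nu\ge\nu^H$ in the complement of the other half-axis, which is a sector of opening $2\pi>\pi/\rho$. Lemma \ref{Lavg} gives $\nu=\nu^H$.
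\end{proof}

\subsection{Conclusion}

Combining Corollary \ref{Cdiag} and Proposition \ref{Pkrein}, we obtain the main result of the paper.

\begin{theorem}\label{Tmain}
Let $d\ge2$, let $\sigma$ and $m$ be real, bounded and measurable, and let Assumption \ref{A1} hold. If $d=2$, assume that one of the four numbers (\ref{cab}) vanishes. Then the eigenvalues of Problem (\ref{Pb}) obey Weyl's law with
\[
c_\pm=\gamma_d\int_{\{\pm m\sigma>0\}}\frac{|m|^{d/2}}{|\det\sigma|^{1/2}}\,dx .
\]
\end{theorem}

\begin{remark}
In the setting of \cite{CCN}, we have $d=3$, $m=1$, and $\sigma=\sigma_-<0$ on a smooth inclusion $\delta\,\Xi_-$, with contrast different from $-1$. For each fixed $\delta$, the theorem shows that the $j$-th negative eigenvalue is equivalent to $\sigma_-\delta^{-2}(6\pi^2j/|\Xi_-|)^{2/3}$ as $j\to+\infty$.
\end{remark}

\noindent In the presence of losses, Assumption \ref{A1} is automatic. This allows us to treat inclusions of any shape, including polyhedra at a contrast arbitrarily close to the critical interval.

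\begin{theorem}\label{Tloss}
Let $d\ge3$, $V=H_0^1(\Om)$ and $m=1$. Let $D\subset\Om$ be any measurable set, and let $\sigma=\kappa$ in $D$ and $\sigma=1$ in $\Om\setminus D$, where $2\pi/d<|\arg\kappa|<\pi$. Then, up to $o(t^{d/2})$, Problem (\ref{Pb}) has
\[
\gamma_d\,|\Om\setminus D|\,t^{d/2}\qquad\mbox{and}\qquad\gamma_d\,|D|\,(t/|\kappa|)^{d/2}
\]
eigenvalues of modulus at most $t$ in any sufficiently thin sectors around $\R_+$ and $\kappa\R_+$ respectively. It has $o(t^{d/2})$ such eigenvalues outside these sectors.
\end{theorem}

\begin{proof}
By the Lax--Milgram theorem, $A$ is invertible. The eigenvalues are the characteristic values of $G=\iota A^{-1}\iota^*$. Let $\phi_1=1_{\Om\setminus D}$, $\phi_2=1_D$, $s_1=1$ and $s_2=\kappa/|\kappa|$. Let $H_k$ be the positive part of $\Re(s_k\phi_kG\phi_k)$. The operator $H=H_1\oplus s_2^{-1}H_2$ is normal, with characteristic values on $\R_+\cup\kappa\R_+$. By Proposition \ref{Papprox}, they have the announced asymptotics and $G-H$ is $\rho$-negligible. Proposition \ref{Prays} applies.
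\end{proof}

\section{Transmission eigenvalues}\label{Strans}

Let $D\subset\R^d$ be a bounded open set. Let $n\in L^\infty(D)$ be real with $\operatorname{ess\,inf}n>0$, and let $a$ be a real symmetric, bounded, measurable and uniformly positive definite matrix function. When $D$ is Lipschitz, with normal $\mathbf n$, the anisotropic transmission eigenvalue problem reads
\begin{equation}\label{ITPa}
\begin{array}{|l}
\mbox{Find }\lambda\in\C\mbox{ and a nonzero }(w,v)\in H^1(D)^2\mbox{ such that}\\[4pt]
\div(a\nabla w)+\lambda nw=0,\quad\Delta v+\lambda v=0\ \mbox{ in }D,\qquad w=v,\quad\mathbf n\cdot a\nabla w=\mathbf n\cdot\nabla v\ \mbox{ on }\partial D.
\end{array}
\end{equation}
Let $\Om$ be the union of two disjoint translates of $D$, and let $V$ be defined by the condition $w=v$ on $\partial D$. Then (\ref{ITPa}) is Problem (\ref{Pb}) with $(\sigma,m)=(a,n)$ on the first copy and $(\sigma,m)=(-I,-1)$ on the second. Assumption \ref{A1} holds, for instance, if $a-I$ and $n-1$ are both uniformly positive, or both uniformly negative, near $\partial D$ \cite{BCH}.

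For $a=I$, the operator $A$ is not Fredholm and one uses another formulation, which makes sense for any $D$:
\begin{equation}\label{ITPi}
\begin{array}{|l}
\mbox{Find }\lambda\in\C\setminus\{0\}\mbox{ and a nonzero }(w,v)\in L^2(D)^2\mbox{ such that}\\[4pt]
\Delta w+\lambda nw=0,\quad\Delta v+\lambda v=0\ \mbox{ in }D,\qquad w-v\in H^2_0(D).
\end{array}
\end{equation}
Algebraic multiplicities are defined by Jordan chains. We assume that
\begin{equation}\label{signn}
n-1\ge c>0\quad\mbox{ or }\quad1-n\ge c>0\qquad\mbox{outside a compact subset of }D.
\end{equation}
This is the condition under which Sylvester \cite{Syl} proved that the spectrum is discrete.

\begin{lemma}\label{LITP}
Under (\ref{signn}), Problem (\ref{ITPi}) is equivalent, for $\lambda\ne0$, to a pencil as in \S\ref{Sred}. The associated pair is asymptotically diagonal, with $c_{++}=\gamma_d\int_Dn^{d/2}dx$, $c_{--}=\gamma_d|D|$ and $c_{+-}=c_{-+}=0$.
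\end{lemma}

\begin{proof}
\textbf{Step 1: the pencil.}
Let $G_0$ be the inverse of the Dirichlet Laplacian $-\Delta$ in $D$. Let $\mathfrak H$ be the space of harmonic functions in $L^2(D)$, and $j:\mathfrak H\to L^2(D)$ the inclusion. The space $\Delta H^2_0(D)$ is closed and its orthogonal complement is $\mathfrak H$. So $G_0f\in H_0^2(D)$ if and only if $j^*f=0$.

If $(w,v)$ solves (\ref{ITPi}), the functions $w-\lambda G_0nw$ and $v-\lambda G_0v$ are harmonic and differ by an element of $H^1_0(D)$. They are therefore equal to the same $h\in\mathfrak H$. With $f_1=nw$ and $f_2=v$, we see that (\ref{ITPi}) is equivalent to $(L-\lambda\Gamma^*J\Gamma)(f_1,f_2,h)=0$ in $L^2(D)^2\times\mathfrak H$, where $\cH_\pm=L^2(D)$ and
\[
L(f_1,f_2,h):=\big(f_1/n-h,\ h-f_2,\ j^*(f_2-f_1)\big),\qquad\Gamma(f_1,f_2,h):=(G_0^{1/2}f_1,\ G_0^{1/2}f_2).
\]
The same computation, applied to polynomials in $\lambda$ modulo $(\lambda-\lambda_1)^k$, identifies the Jordan chains at any $\lambda_1\ne0$.

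The operator $L$ is self-adjoint. Eliminating $f_1$ and $f_2$ reduces it to $j^*(1-n)j$. For compact $E\subset D$, the operator $1_Ej$ is compact, by interior regularity. So (\ref{signn}) shows that $j^*(1-n)j$ is a compact perturbation of a uniformly definite operator. Hence $L$ is Fredholm.

\medskip\noindent
\textbf{Step 2: invertibility at one point} (compare \cite{Syl}).
Let $(w,v)$ solve (\ref{ITPi}) with $\lambda=-\tau^2<0$. Label the pairs $(w,n)$ and $(v,1)$ as $(z,q)$ and $(z',q')$ in such a way that $q-q'\ge c$ outside a compact set. The function $u=z'-z\in H^2_0(D)$ satisfies $(\Delta-\tau^2q')u=\tau^2(q'-q)z$. Testing with $z$ and using $\Delta z=\tau^2qz$ gives $\int(q-q')u\overline z=-\int(q-q')|z|^2$. Testing with $u$ then gives
\[
\int_D|\nabla u|^2+\tau^2q'|u|^2+\tau^2(q-q')|z|^2\,dx=0.
\]
For real $\zeta\in C^\infty_0(D)$, Caccioppoli's identity yields $\tau^2\int q\zeta^2|z|^2\le\int|\nabla\zeta|^2|z|^2$. Therefore $\int(q-q')|z|^2\ge(c-C\tau^{-2})\|z\|^2_{L^2}$, and $u=z=0$ for large $\tau$. The pencil is then injective, self-adjoint and Fredholm at $-\tau^2$, hence invertible.

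\medskip\noindent
\textbf{Step 3: approximation.}
For $\phi\in L^\infty(D)$, the operator $j^*\phi G_0^{1/2}$ is $d$-negligible. Indeed, for compact $E\subset D$, the operator $j^*1_E\phi G_0^{1/2}$ is $d$-negligible because $j^*1_E$ is compact. Moreover, $G_0^{1/2}$ maps $L^2(D)$ to $H_0^1(D)$, so $[1_{D\setminus E}\phi G_0^{1/2}]_d\to0$ as $|D\setminus E|\to0$ by Lemma \ref{Lsmall}.

Set $P(\varphi_1,\varphi_2):=(nG_0^{1/2}\varphi_1,\,-G_0^{1/2}\varphi_2,\,0)$. Then
\[
(\Gamma^*-LP)(\varphi_1,\varphi_2)=\big(0,\,0,\,j^*(nG_0^{1/2}\varphi_1+G_0^{1/2}\varphi_2)\big),
\]
so $\Gamma^*-LP$ is $d$-negligible. As in (\ref{param}), $\cG-\Gamma P=\Gamma B(\Gamma^*-LP)+\Gamma(BL-I)P$ is $\rho$-negligible. Finally, $\Gamma P=G_0^{1/2}nG_0^{1/2}\oplus(-G_0)$, and the first block has the same nonzero eigenvalues as $n^{1/2}G_0n^{1/2}$. Proposition \ref{Papprox} with $\sigma=I$ gives the constants.
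\end{proof}

\noindent In both problems we have $c_{+-}=c_{-+}=0$. So Propositions \ref{Preal} and \ref{Pkrein} apply in every dimension $d\ge2$, and we obtain the following theorem.

\begin{theorem}\label{Ttrans}
Consider either Problem (\ref{ITPa}), on a Lipschitz set and under Assumption \ref{A1}, or Problem (\ref{ITPi}), on an arbitrary bounded open set and under (\ref{signn}). In the second case set $a=I$. Then the transmission eigenvalues obey Weyl's law with
\[
c_+=\gamma_d\int_D\Big(\frac{n^{d/2}}{\sqrt{\det a}}+1\Big)dx,\qquad c_-=0 .
\]
Moreover, the number of eigenvalues in $(0;t]$ is at least
\[
\gamma_d\,\Big|\int_D\Big(\frac{n^{d/2}}{\sqrt{\det a}}-1\Big)dx\Big|\;t^{d/2}-o(t^{d/2}).
\]
\end{theorem}

\begin{remark}
The lower bound was known for smooth data \cite{LV13}. For nonsmooth coefficients, the existence results for real eigenvalues that we know of \cite{CGH,SS} require the contrast to keep its sign throughout $D$. Here the sign matters only near $\partial D$.
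\end{remark}

\section{Maxwell's equations}\label{Smax}

Let $\Om\subset\R^3$ be a bounded Lipschitz open set. Let $\eps$ and $\mu$ be real functions such that $\eps^{\pm1},\mu^{\pm1}\in L^\infty(\Om)$. We consider
\begin{equation}\label{Max}
\begin{array}{|l}
\mbox{Find }\lambda\in\C\setminus\{0\}\mbox{ and }E\in W\setminus\{0\}\mbox{ such that}\\[4pt]
\displaystyle\int_\Om\mu^{-1}\curl E\cdot\curl\overline F\,dx=\lambda\int_\Om\eps E\cdot\overline F\,dx,\qquad\forall F\in W,
\end{array}
\end{equation}
for two choices of $W$. For a cavity with perfectly conducting walls, $W=H_0(\curl;\Om)$. For the transmission problem, $\Om$ consists of two copies of a Lipschitz set $D$, and $W$ consists of the pairs $(E,E')\in H(\curl;D)^2$ with $E-E'\in H_0(\curl;D)$.

On a bounded Lipschitz set, the spaces $\curl H(\curl)$ and $\curl H_0(\curl)$ are closed in $L^2$ and are equal to $\curl(H^1)^3$ and $\curl(H^1_0)^3$ respectively \cite{CM}. In both cases, it follows that $\curl W$ is closed and equal to $\curl W^1$, where $W^1:=W\cap H^1(\Om)^3$. Let $W_0$ be the space of curl-free fields in $W$. We assume that the two static problems are well-posed.

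\begin{assumption}\label{A2}
The form $\int_\Om\eps E\cdot\overline F$ on $W_0$ and the form $\int_\Om\mu^{-1}E\cdot\overline F$ on $\curl W$ define isomorphisms from these spaces onto their antiduals.
\end{assumption}

\noindent For a simply connected cavity with connected boundary, this amounts to the well-posedness of the scalar Dirichlet problem with coefficient $\eps$ and of the scalar Neumann problem with coefficient $\mu$, as in \cite{BCC14}. For positive coefficients in a cavity, Weyl's law is known \cite{Fil}.

\begin{theorem}\label{Tmax}
Under Assumption \ref{A2}, the eigenvalues of Problem (\ref{Max}) obey Weyl's law with
\[
c_\pm=\frac1{3\pi^2}\int_\Om(\eps\mu)_\pm^{3/2}\,dx .
\]
At least $\frac1{3\pi^2}\big|\int_\Om\sign(\eps)(\eps\mu)_+^{3/2}dx\big|\,t^{3/2}-o(t^{3/2})$ of them lie in $(0;t]$.
\end{theorem}

\begin{proof}
\textbf{Step 1: reduction.}
Let $j:W_0\to L^2(\Om)^3$ be the inclusion, and set $\Pi:=I-j(j^*\eps j)^{-1}j^*\eps$. This bounded operator vanishes on $W_0$, and its range is $\eps$-orthogonal to $W_0$. Let $W_1$ be the orthogonal complement of $W^1\cap W_0$ in $W^1$, and $\varpi:W^1\to W_1$ the orthogonal projection. Then $\curl:W_1\to\curl W$ is an isomorphism.

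In the decomposition $W=W_0\oplus\Pi W_1$, Problem (\ref{Max}) is block diagonal, and the first block is invertible for $\lambda\ne0$. The second block is a pencil on $W_1$ as in \S\ref{Sred}, with
\[
L=\curl^*\mu^{-1}\curl,\qquad\Gamma=|\eps|^{1/2}\Pi\iota,\qquad J=\sign\eps .
\]
Here $\iota$ is the embedding of $W^1$ (or of $W_1$) in $L^2$, to which Lemma \ref{Lsmall} applies. By Assumption \ref{A2}, we may take $\lambda_0=0$. Thus $\cG=|\eps|^{1/2}G|\eps|^{1/2}$ with $G:=\Pi\iota L^{-1}\iota^*\Pi^*$.

\medskip\noindent
\textbf{Step 2: approximation of $\Pi$.}
Freeze $\eps$ and $\mu$ as in \S\ref{Sfrozen}. Set $g:=(1-\Delta)^{-1}$, $\mathsf p:=\curl\curl g$ and $Z_\eta:=\sum_Q\chi_Q\mathsf p\chi_Q$. We claim that
\begin{equation}\label{PiZ}
\Pi\iota\approx_3Z_\eta\iota .
\end{equation}
Since $I=\mathsf p-\nabla\div g+g$, we have, modulo compact operators on $L^2$,
\[
\chi_Q^2\equiv\chi_Q\mathsf p\chi_Q-\nabla(\chi_Q\div g\chi_Q\,\cdot),\qquad\chi_Q\mathsf p\chi_Q\equiv\curl(\chi_Q\curl g\chi_Q\,\cdot).
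\]
The operator $\Pi$ annihilates the gradient in the first relation. With Lemma \ref{Lsmall}, this gives $\Pi\iota\approx_3\Pi Z_\eta\iota$. The operator $j^*$ annihilates the curl in the second relation, so $j^*\eps^\eta Z_\eta$ is compact. By (E) and Lemma \ref{Lsmall}, we also have $(\eps-\eps^\eta)Z_\eta\iota\approx_30$. Hence $(I-\Pi)Z_\eta\iota\approx_30$, and (\ref{PiZ}) follows.

\medskip\noindent
\textbf{Step 3: approximation of $G$.}
Let $P_\eta:=\sum_Q\mu_Q\chi_Qg\chi_Q$, which maps $L^2$ to $W^1$. We have $\curl\varpi P_\eta=\curl P_\eta$, and $\curl\curl\chi_Qg\chi_Q\equiv\chi_Q\mathsf p\chi_Q$. The integration by parts of Proposition \ref{Papprox} therefore gives $L\varpi P_\eta\approx_3\iota^*Z_\eta$. Since $Z_\eta$ is self-adjoint, (\ref{PiZ}) turns this into $L^{-1}\iota^*\Pi^*\approx_3\varpi P_\eta$. Using $\Pi\iota\varpi=\Pi\iota$ and (\ref{PiZ}) once more, we get
\[
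G\approx_{3/2}\Pi\iota P_\eta\approx_{3/2}Z_\eta\iota P_\eta\approx_{3/2}\sum_Q\mu_Q\,\chi_Q^2\,\mathsf pg\,\chi_Q^2 .
\]
In the last step, the two operators differ by a pseudodifferential operator of order $-3$, which is $3/2$-negligible.

The operator $\mathsf pg$ is nonnegative, and its principal symbol is $|\xi|^{-2}$ times an orthogonal projection of rank two. So \cite{BS77} gives $y^{3/2}N(y;\chi_Q^2\mathsf pg\chi_Q^2)\to(3\pi^2)^{-1}\int\chi_Q^6$. We now multiply on both sides by the functions $\eps_\pm^{1/2}$ and freeze them, exactly as at the end of the proof of Proposition \ref{Papprox}. We find that $(\cG,J)$ is asymptotically diagonal, with
\[
c_{\alpha\beta}=\frac1{3\pi^2}\int_{\{\alpha\mu>0,\ \beta\eps>0\}}|\eps\mu|^{3/2}\,dx .
\]
Propositions \ref{Preal} and \ref{Pkrein} complete the proof.
\end{proof}

\begin{corollary}
Let $D\subset\R^3$ be a bounded Lipschitz open set, and let $\eps,\mu\in L^\infty(D)$ be bounded below by a positive constant. Assume that each of $\eps-1$ and $\mu-1$ is uniformly positive or uniformly negative in $D$. Then the Maxwell transmission eigenvalues obey Weyl's law with $c_+=\frac1{3\pi^2}\int_D(1+(\eps\mu)^{3/2})\,dx$ and $c_-=0$.
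\end{corollary}

\begin{proof}
These eigenvalues are those of (\ref{Max}) for the transmission space $W$, with coefficients $(\eps,\mu)$ on the first copy of $D$ and $(-1,-1)$ on the second. We check Assumption \ref{A2} by T-coercivity, as in \cite{BCH}. The involutions $T_1(E,E')=(E,2E-E')$ and $T_2(E,E')=(E-2E',-E')$ preserve $W_0$ and $\curl W$. Let $b$ be the form with weight $(q,-1)$, where $q=\eps$ or $q=\mu^{-1}$. For $U=(E,E')$,
\[
\Re b(U,T_1U)=\int_D(q-1)|E|^2+|E-E'|^2,\qquad\Re b(U,T_2U)=\int_Dq|E-E'|^2+(1-q)|E'|^2 .
\]
One of these two expressions is coercive, and the Lax--Milgram theorem applies.
\end{proof}

\section{Two counterexamples}\label{Sex}

\noindent\textbf{The law fails in dimension one.}
Take $\Om=(-1;2)$, $V=H^1_0(\Om)$ and $\sigma=m=\sign x$. Up to a factor, the solution which vanishes at $-1$ is $\sin(\sqrt\lambda(|x|-1))/\sqrt\lambda$. So the eigenvalues are the numbers $\pi^2j^2$, $j\ge1$, and they are simple. Assumption \ref{A1} holds, but the counting function is equivalent to $\sqrt t/\pi$, whereas formula (\ref{cpm}) would give $3\sqrt t/\pi$. The negative material cancels an equal length of positive material. Theorem \ref{Tmain} shows that such a cancellation cannot affect the leading term of a well-posed problem with $m\sigma>0$ when $d\ge2$.

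\medskip
\noindent\textbf{A compact resolvent is not enough.}
Take $\Om=B(0,2)\subset\R^3$, $V=H_0^1(\Om)$ and $m=1$. Let $\sigma=-1$ in $B(0,1)$ and $\sigma=1$ elsewhere. The operator $-\div(\sigma\nabla\cdot)$, with domain $\{u\in H_0^1(\Om):\div(\sigma\nabla u)\in L^2(\Om)\}$, is self-adjoint with compact resolvent \cite{CPP}.

Let $Y$ run through an orthonormal basis of spherical harmonics, and denote by $\ell$ the degree of $Y$. Let $h_Y\in H_0^1(\Om)$ be equal to $Y$ on the unit sphere and harmonic on both sides of it. With $q_\ell=2^{-2\ell-1}$, separation of variables gives
\[
b_\ell:=\int_\Om\sigma|\nabla h_Y|^2dx=\frac{1+2\ell q_\ell}{1-q_\ell}\underset{\ell\to\infty}{\longrightarrow}1,\qquad\|h_Y\|^2_{L^2}\sim\frac1\ell .
\]
The inverse of the operator is $G_{\rm D}+\sum_Yb_\ell^{-1}(\cdot,h_Y)_{L^2}h_Y$, where $G_{\rm D}$ is the inverse with a Dirichlet condition on the unit sphere. The sum has eigenvalues equivalent to $1/\ell$, with multiplicity $2\ell+1$, and $G_{\rm D}$ is $2$-negligible. By Lemma \ref{LA1}(d), the number of eigenvalues in $(0;t]$ is equivalent to $t^2$, instead of being of order $t^{3/2}$. At the critical contrast, the surface plasmons thus outnumber the volume modes, and Assumption \ref{A1} cannot be replaced by compactness of the resolvent.

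\appendix
\section{Appendix}

We collect here the classical results used above. The first one follows from Ky Fan's inequalities
\[
N(y+y';X+Y)\le N(y;X)+N(y';Y),\qquad N(yy';XY)\le N(y;X)+N(y';Y),
\]
and from the analogue of the first of them for $N_\pm$ (see \cite[Chap.~11]{BS87}).

\begin{lemma}\label{LA1}
Let $\rho>0$.
\begin{itemize}
\item[(a)] $[X^*]_\rho=[X]_\rho$, and $[X+Y]_\rho^{1/(1+\rho)}\le[X]_\rho^{1/(1+\rho)}+[Y]_\rho^{1/(1+\rho)}$.
\item[(b)] If $[X]_\rho<\infty$ and $T$ is bounded, then $[TX]_\rho$ and $[XT]_\rho$ are at most $\|T\|_{\rm ess}^\rho[X]_\rho$. In particular, they vanish if $T$ is compact.
\item[(c)] $[XY]_\rho\le2\,[X]_{2\rho}^{1/2}[Y]_{2\rho}^{1/2}$ when both factors are finite.
\item[(d)] Let $X$ and $X_\eta$ be self-adjoint, with $X\approx_\rho X_\eta$. If $\lim_{y\to0}y^\rho N_\pm(y;X_\eta)=c_\eta^\pm$ and $c_\eta^\pm\to c^\pm$, then $\lim_{y\to0}y^\rho N_\pm(y;X)=c^\pm$.
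\end{itemize}
\end{lemma}

\begin{lemma}[Schur, Weyl; see {\cite[Chap.~I and II]{GK1}}]\label{LA2}
Let $z_j$ be the nonzero eigenvalues of a compact operator $X$, ordered by decreasing modulus. There is an orthonormal system $(e_j)$ such that $(Xe_j,e_j)=z_j$. For all $k$, we have $\prod_{j\le k}|z_j|\le\prod_{j\le k}s_j(X)$. For all $p>0$, we have $\prod_j(1+|z_j|^p)\le\prod_j(1+s_j(X)^p)$.
\end{lemma}

\noindent Finally, let $J=I\oplus(-I)$, and consider the convex set of operators $J+\eps I+X$ with $\eps\in(-1;1)$ and $X$ compact and self-adjoint. They are self-adjoint and Fredholm. The spectral flow along a path in this set is the net number of eigenvalues passing from $(-\infty;0)$ to $[0;+\infty)$. It is homotopy invariant \cite{Phi}, so it depends only on the endpoints. Let $\Xi(Y)$ be the flow from $J$ to $Y$. Computing it along segments gives the following properties.

\begin{lemma}\label{LA3}
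If $Y\le Y'$, then $\Xi(Y)\le\Xi(Y')$. In general,
\[
|\Xi(Y')-\Xi(Y)|\le\operatorname{rank}(Y'-Y),\qquad|\Xi(Y')-\Xi(Y)|\le\sum_{0\le\tau\le1}\dim\ker\big(Y+\tau(Y'-Y)\big).
\]
\end{lemma}

\begin{thebibliography}{99}\small
\bibitem{Agm} S. Agmon. On the eigenfunctions and on the eigenvalues of general elliptic boundary value problems. \emph{Comm. Pure Appl. Math.} 15, 1962.
\bibitem{BS72} M.Sh. Birman, M.Z. Solomyak. Spectral asymptotics of nonsmooth elliptic operators I. \emph{Trans. Moscow Math. Soc.} 27, 1972.
\bibitem{BS77} M.Sh. Birman, M.Z. Solomyak. Asymptotics of the spectrum of pseudodifferential operators with anisotropic-homogeneous symbols. \emph{Vestnik Leningrad. Univ.} 13, 1977.
\bibitem{BS87} M.Sh. Birman, M.Z. Solomyak. \emph{Spectral theory of self-adjoint operators in Hilbert space}. Reidel, 1987.
\bibitem{BCC12} A.-S. Bonnet-Ben Dhia, L. Chesnel, P. Ciarlet Jr. T-coercivity for scalar interface problems between dielectrics and metamaterials. \emph{ESAIM Math. Model. Numer. Anal.} 46, 2012.
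\bibitem{BCC14} A.-S. Bonnet-Ben Dhia, L. Chesnel, P. Ciarlet Jr. T-coercivity for the Maxwell problem with sign-changing coefficients. \emph{Comm. Partial Differential Equations} 39, 2014.
\bibitem{BCH} A.-S. Bonnet-Ben Dhia, L. Chesnel, H. Haddar. On the use of T-coercivity to study the interior transmission eigenvalue problem. \emph{C. R. Math. Acad. Sci. Paris} 349, 2011.
\bibitem{CPP} C. Cacciapuoti, K. Pankrashkin, A. Posilicano. Self-adjoint indefinite Laplacians. \emph{J. Anal. Math.} 139, 2019. arXiv:1611.00696.
\bibitem{CGH} F. Cakoni, D. Gintides, H. Haddar. The existence of an infinite discrete set of transmission eigenvalues. \emph{SIAM J. Math. Anal.} 42, 2010.
\bibitem{CCN} L. Chesnel, X. Claeys, S.A. Nazarov. Spectrum of a diffusion operator with coefficient changing sign over a small inclusion. arXiv:1401.2146.
\bibitem{CM} M. Costabel, A. McIntosh. On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains. \emph{Math. Z.} 265, 2010.
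\bibitem{Fil} N. Filonov. Weyl asymptotics of the spectrum of the Maxwell operator in Lipschitz domains of arbitrary dimension. \emph{Algebra i Analiz} 25, 2013.
\bibitem{FN} J. Fornerod, H.-M. Nguyen. The Weyl law of transmission eigenvalues and the completeness of generalized transmission eigenfunctions without complementing conditions. \emph{SIAM J. Math. Anal.} 55, 2023.
\bibitem{GK1} I.C. Gohberg, M.G. Krein. \emph{Introduction to the theory of linear nonselfadjoint operators}. AMS, 1969.
\bibitem{GK2} I.C. Gohberg, M.G. Krein. \emph{Theory and applications of Volterra operators in Hilbert space}. AMS, 1970.
\bibitem{LV12} E. Lakshtanov, B. Vainberg. Remarks on interior transmission eigenvalues, Weyl formula and branching billiards. \emph{J. Phys. A} 45, 2012.
\bibitem{LV13} E. Lakshtanov, B. Vainberg. Bounds on positive interior transmission eigenvalues. \emph{Inverse Problems} 28, 2012; Applications of elliptic operator theory to the isotropic interior transmission eigenvalue problem. \emph{Inverse Problems} 29, 2013.
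\bibitem{MMV} R. Mandel, Z. Moitier, B. Verf\"urth. Nonlinear Helmholtz equations with sign-changing diffusion coefficient. arXiv:2107.14516.
\bibitem{MM} A.S. Markus, V.I. Matsaev. Comparison theorems for spectra of linear operators and spectral asymptotics. \emph{Trudy Moskov. Mat. Obshch.} 45, 1982.
\bibitem{NN} H.-M. Nguyen, Q.-H. Nguyen. The Weyl law of transmission eigenvalues and the completeness of generalized transmission eigenfunctions. \emph{J. Funct. Anal.} 281, 2021.
\bibitem{PV} V. Petkov, G. Vodev. Asymptotics of the number of the interior transmission eigenvalues. \emph{J. Spectr. Theory} 7, 2017.
\bibitem{Phi} J. Phillips. Self-adjoint Fredholm operators and spectral flow. \emph{Canad. Math. Bull.} 39, 1996.
\bibitem{Rob} L. Robbiano. Counting function for interior transmission eigenvalues. \emph{Math. Control Relat. Fields} 6, 2016.
\bibitem{SS} V. Serov, J. Sylvester. Transmission eigenvalues for degenerate and singular cases. \emph{Inverse Problems} 28, 2012.
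\bibitem{Syl} J. Sylvester. Discreteness of transmission eigenvalues via upper triangular compact operators. \emph{SIAM J. Math. Anal.} 44, 2012.
\end{thebibliography}

\end{document}
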